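\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Donaldson's theorem for families]{On Donaldson's theorem for
families of four-manifolds with arbitrary monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We take a smooth bundle of closed oriented $4$-manifolds with $b_1=0$ and
signature $\sigma$ and form the generating series of the loci in the base
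over which an integral class becomes anti-self-dual. We show that this
series is the product of $\vartheta^{-\sigma}$ with a holomorphic modular
form of weight $b^+$ for the theta group. For $b^+=0$ this is Donaldson's
diagonalization theorem. No invariant spin$^c$ structure is required. For
$2\CP^2\#n\overline{\CP}{}^2$ with $n\ge5$ it follows that the second
rational cohomology of the orthogonal group, which has dimension
$\lceil(n-2)/8\rceil$, has an image of dimension at most $1$ in the
cohomology of the mapping class group. For $n\ge11$ no subgroup of finite
index of the orthogonal group lifts to the mapping class group.
\end{abstract}

\maketitle

\section*{Introduction}
In 1983 S. Donaldson \cite{donaldson} showed that a definite intersection
form of a smooth closed simply connected $4$-manifold is diagonal. The
proof by means of the Seiberg-Witten equations has two halves. Gauge
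theory shows that the lattice has no characteristic vector whose norm is
smaller than the rank $s$. Elkies \cite{elkies} deduced from this that the
theta series of the lattice is $\vartheta^s$, where
$$\vartheta(\tau)=\sum_{n\in\Z}t^{n^2},\qquad t=e^{\pi i\tau},$$
and the coefficient of $t$ then exhibits an orthonormal basis.

For a manifold $X$ with $b^+>0$ the same equations give information on
bundles $E\to B$ with fibre $X$. The self-dual harmonic forms on the
fibres form a vector bundle $H^+$ of rank $b^+$ over $B$. Baraglia
\cite{baraglia-constraints} proved that $c_1(\mathfrak s)^2\le\sigma(X)$
if the Euler class $e$ of $H^+$ is nonzero and $\mathfrak s$ is a
spin$^c$ structure which extends over the family. This result and related
ones \cite{kkn} have been used to find topological bundles that cannot be
smoothed. They need a characteristic vector that is fixed by the
monodromy. If the intersection lattice $L$ is odd there is in general no
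such vector, for instance if the monodromy group is a Zariski dense
subgroup of $O(L)$. The problem treated here is to find the form that
Donaldson's theorem takes for a family with arbitrary monodromy.

One can state this as a question on characteristic classes. A cohomology
class of the arithmetic group $O(L)$ gives a characteristic class of
bundles with fibre $X$, and one asks which relations between these classes
are forced by smoothness. The basic examples are the wall classes
$$N(m)\in H^{b^+}(B;\Q).$$
For $m>0$ the class $N(m)$ is dual to the locus over which an integral
class of square $-m$ is anti-self-dual, and $N(0)=e$. These are the pull
backs of the special cycles of Kudla and Millson \cite{km-ihes}. Tshishiku
\cite{tshishiku} showed that such cycles give nonzero characteristic
classes for the $K3$ surface and for certain manifolds of high dimension.
To our knowledge no relations for general $m$ were known, apart from those
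that hold already in the cohomology of $O(L)$.

We prove that for every smooth family with $b_1(X)=0$ and oriented $H^+$
one has
$$\sum_{m\ge0}N(m)t^m=\vartheta(\tau)^{-\sigma(X)}\,G(\tau),$$
where $G$ is a holomorphic modular form of weight $b^+$ for the theta
group (Theorem \ref{main}). Thus the first $\lfloor b^+/4\rfloor+1$ wall
classes determine all the others, however large $b^-$ may be. For $b^+=0$
the form $G$ is the constant $1$, and we are back at Donaldson's theorem.
For $b^+=2$ each $N(m)$ is an explicit multiple of $e$, and if $e\ne0$
then every definite orthogonal summand of $L$ that is stable under the
monodromy is diagonal. For odd $b^+$ the classes $N(m)$ vanish by
symmetry. We therefore prove the theorem with harmonic polynomials as
coefficients; in this form it has content for both parities.

The proof follows the two halves above. The first is a wall crossing
argument of the kind developed by Li and Liu \cite{li-liu} and by Baraglia
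and Konno \cite{bk}, applied to infinitely many spin$^c$ structures at
once. The idea of summing over an invariant set of spin$^c$ structures is
due to Ruberman \cite{ruberman} and has been used extensively in
\cite{konno,baraglia-mcg,baraglia-odd}. In the second half Elkies' theta
series is replaced by those of Kudla and Millson \cite{km-1,km-ihes} and
of Funke and Millson \cite{fm}. Gauge theory sees only the walls of short
characteristic vectors, and the modular transformation carries this
information over to all the other walls. Indefinite theta series have
entered gauge theory before, in the wall crossing formulas for the
Donaldson invariants of a single manifold with $b^+=1$ \cite{gz,mw}.

Our results are stated with coefficients of characteristic $0$ and say
nothing about torsion. We give a smooth family for which the series with
harmonic coefficients is nonzero, but we do not determine which forms $G$
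occur. In particular we do not know whether $e$ can be nonzero in rational
cohomology when $b^+=2$.

In the last section we consider $X=2\CP^2\#n\overline{\CP}{}^2$. Here the
wall classes, together with those of characteristic vectors, span the
second cohomology of the orthogonal group. We can therefore determine the
map from this space to the cohomology of the mapping class group, up to
the question on $e$ just mentioned. Baraglia \cite{baraglia-mcg} showed
for certain connected sums of $\CP^2$ and $\overline{\CP}{}^2$ that the
mapping class group does not split over $O(L)$. We find that for $n\ge11$
it does not split over any subgroup of finite index, and that the
obstructions to smoothing a bundle over a surface include a rational
vector space whose dimension grows linearly with $n$.

\section{Wall classes and their theta series}
In this section no $4$-manifold occurs. Let $L$ be a unimodular lattice
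with bilinear form $x\cdot y$ of signature $(b^+,b^-)$ and let
$V=L\otimes\R$. We put
$$q=b^+,\qquad s=b^--b^+,\qquad (x,y)=-x\cdot y,\qquad Q(x)=(x,x).$$
A vector $c\in L$ is characteristic if $(c,x)\equiv Q(x)\bmod2$ for all
$x\in L$; one has then $Q(c)\equiv s\bmod 8$. The vectors $c/2$ with $c$
characteristic form a coset $L^{\sh}$ of $L$, the shadow.

Let $D$ be the contractible space of $q$-dimensional subspaces
$z\subset V$ on which $x\cdot x$ is positive definite. We fix an
orientation of the tautological bundle $H^+$ on $D$ and denote by $O^+(L)$
the subgroup of $O(L)$ preserving it. For $z\in D$ we write $x=x_++x_-$
with $x_+\in z$, $x_-\in z^\perp$, and we put $|x_+|^2=-Q(x_+)$,
$|x_-|^2=Q(x_-)$. The majorant belonging to $z$ is
\begin{equation}\label{majorant}
|x|^2=|x_+|^2+|x_-|^2=Q(x)+2|x_+|^2 .
\end{equation}
For $k\ge0$ let $\cH_k$ be the space of homogeneous polynomial functions
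of degree $k$ on the cone $\{v\in V\otimes\C\mid Q(v)=0\}$. This is a
model for the harmonic polynomials of degree $k$, and $\cH_0=\C$. For
$x\in V$ we denote by $x^{[k]}\in\cH_k$ the function $v\mapsto(v,x)^k$.

Let $B$ be a closed connected manifold with universal cover $\tilde B$ and
fundamental group $\Pi$, and let $\rho:\Pi\to O^+(L)$ be a homomorphism.
We choose a smooth equivariant map $\tilde B\to D$, called the period map;
it is unique up to equivariant homotopy. Then $H^+$ becomes an oriented
vector bundle on $B$, whose Euler class we denote by $e$, and $\cH_k$
becomes a local system on $B$.

Let $\Omega\subset\frac12L$ be a $\Pi$-stable set on which $Q$ is
constant. On the covering
$$p:B_\Omega=(\tilde B\times\Omega)/\Pi\longrightarrow B$$
the bundle $H^+$ has the section $x_+$. By (\ref{majorant}) the function
$|x_+|$ is proper on $B_\Omega$. The Thom class of $H^+$ therefore pulls
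back to a class with compact support
$$w_\Omega\in H^q_c(B_\Omega;\Q),$$
which does not depend on the period map. Summation over the sheets gives
$$N_k(\Omega)=p_!(w_\Omega\otimes x^{[k]})\in H^q(B;\cH_k).$$
We write $N_k(m)$ and $N_k^{\sh}(m)$ for this class if $\Omega$ is the set
of all $x$ with $Q(x)=m$ in $L$ and in $L^{\sh}$ respectively. If $x\ne0$
and $Q(x)\le0$, the section $x_+$ has no zeros. Hence these classes vanish
for $m<0$, and one has $N_0(0)=e$ and $N_k(0)=0$ for $k>0$. With
$t^m=e^{\pi im\tau}$ we put
$$\Theta_k(\tau)=\sum_{m\ge0}N_k(m)t^m,\qquad
\Theta_k^{\sh}(\tau)=\sum_{m\ge0}N^{\sh}_k(m)t^m .$$

The modularity of such series is due to Kudla and Millson \cite{km-ihes}
for $k=0$ and to Funke and Millson \cite{fm} in general. Since we need the
exact transformation formulas we give a proof. For $v\in V\otimes\C$ let
$\partial_v$ be the derivative in direction $v$ and put
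$$A_v=\frac12\Bigl((v,x)-\frac1{2\pi}\partial_v\Bigr).$$
We write $\hat f(x')=\int_Vf(x)e^{2\pi i(x,x')}dx$, where $L$ has covolume
$1$.

\begin{lemma}\label{fourier}
Fix $z\in D$, let $f=A_{v_1}\cdots A_{v_l}e^{-\pi|x|^2}$, and for
$\tau=\xi+iy$ in the upper half plane put
$$f_\tau(x)=y^{(q-l)/2}f(\sqrt y\,x)e^{\pi i\xi Q(x)}.$$
Then the Fourier transform of $f_{-1/\tau}$ is
$(\tau/i)^{s/2}\tau^lf_\tau$.
\end{lemma}

{\it Proof.}
One has $f_\tau=D^\tau_{v_1}\cdots D^\tau_{v_l}\gamma_\tau$ with
$$\gamma_\tau(x)=y^{q/2}e^{\pi i(\tau|x_-|^2-\bar\tau|x_+|^2)},\qquad
D_v^\tau=\frac1{2y}\Bigl(i\bar\tau(v,x)-\frac1{2\pi}\partial_v\Bigr).$$
The Fourier transform of $\gamma_{-1/\tau}$ is
$$(\tau/i)^{b^-/2}(i\bar\tau)^{q/2}|\tau|^{-q}\gamma_\tau
=(\tau/i)^{s/2}\gamma_\tau .$$
Under the Fourier transform, multiplication by $(v,x)$ turns into
$\partial_v/2\pi i$ and $\partial_v$ turns into multiplication by
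$-2\pi i(v,x)$. So $D_v^{-1/\tau}$ turns into $\tau D_v^\tau$, and the
assertion follows.

\medskip
Let $U$ be the Thom form of Mathai and Quillen \cite{mq} on the bundle
$H^+$ over $D$, normalized to have Gaussian factor $e^{-2\pi|\cdot|^2}$.
For $x\in V$ let $u(x)$ be its pull back under the section $x_+$. This is
a closed $q$-form on $D$, equivariant in $x$ under $O^+(L)$. By
\cite{branchereau} (see also \cite{garcia}), $e^{-\pi Q(x)}u(x)$ is a
constant multiple of the Schwartz form of \cite{km-1}. Explicitly, at a
point $z$ one has
\begin{equation}\label{kmform}
e^{-\pi Q(x)}u(x)=\mathrm{const}\cdot\sum_{\alpha_1,\dots,\alpha_q}
\bigl(A_{v_{\alpha_1}}\cdots A_{v_{\alpha_q}}e^{-\pi|x|^2}\bigr)\,
\omega_{\alpha_11}\wedge\dots\wedge\omega_{\alpha_qq}.
\end{equation}
Here the $v_\alpha$ form an orthonormal basis of $z^\perp$, and the
$\omega_{\alpha\mu}$ are the matrix coordinates on
$T_zD=\mathrm{Hom}(z,z^\perp)$ with respect to this basis and an oriented
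orthonormal basis of $z$. For $Q(v)=0$ we put
\begin{equation}\label{phi}
\varphi(x)=A_v^k\bigl(e^{-\pi Q(x)}u(x)\bigr)
=e^{-\pi Q(x)}\Bigl((v,x)-\frac1{4\pi}\partial_v\Bigr)^ku(x).
\end{equation}
As a function of $v$ this is a closed form with values in $\cH_k$, which
we pull back to $\tilde B$. By (\ref{kmform}) its coefficients are linear
combinations of functions as in Lemma \ref{fourier} with $l=q+k$, and we
define $\varphi_\tau$ accordingly.

\begin{lemma}\label{classes}
Let $\Omega$ be as above, with $Q=m$ on $\Omega$. Then the closed form
$\sum_{x\in\Omega}\varphi_\tau(x)$ on $B$ has the cohomology class
$N_k(\Omega)t^m$.
\end{lemma}

{\it Proof.}
Since $Q(v)=0$, the operators $(v,x)$ and $\partial_v$ commute, and we can
expand (\ref{phi}) by the binomial theorem. By Cartan's formula one has
$\partial_vu(x)=d\psi_v(x)$, where $\psi_v(x)$ is the pull back under
$x_+$ of the contraction of $U$ with the vertical vector field $v_+$. Each
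term containing $\partial_v$ is therefore the differential of a form that
is equivariant in $(v,x)$. Locally on $\tilde B$ this form and its
derivatives are bounded by a polynomial in $|x|$ times
$e^{-2\pi y|x_+|^2}$. By (\ref{majorant}) these primitives can be summed
over $\Omega$, so that all such terms contribute an exact form on $B$.

What remains is $t^m\sum_{x\in\Omega}(v,x)^ku(\sqrt y\,x)$. Here
$u(\sqrt y\,x)$ is the pull back under $x_+$ of a rapidly decreasing Thom
form on the bundle $H^+$ over $B$. It differs from a Thom form with
compact support by the differential of a rapidly decreasing form, whose
pull backs can again be summed over $\Omega$. This proves the assertion.

\begin{proposition}\label{modular}
The series $\Theta_k$ and $\Theta_k^{\sh}$ converge on the upper half
plane and satisfy $\Theta_k(\tau+2)=\Theta_k(\tau)$ and
\begin{align}
\Theta_k(-1/\tau)&=(\tau/i)^{s/2}\tau^{q+k}\,\Theta_k(\tau),\label{S}\\
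\Theta_k(1-1/\tau)&=(\tau/i)^{s/2}\tau^{q+k}\,\Theta^{\sh}_k(\tau).
\label{shadow}
\end{align}
\end{proposition}

{\it Proof.}
The sums of $\varphi_\tau(x)$ over $L$ and over $L^{\sh}$ converge
absolutely with all derivatives. By Lemma \ref{classes} their cohomology
classes are $\Theta_k(\tau)$ and $\Theta_k^{\sh}(\tau)$. Poisson summation
and Lemma \ref{fourier} give (\ref{S}). For $x\in L$ and $c$
characteristic one has
$\varphi_{\tau+1}(x)=\varphi_\tau(x)e^{2\pi i(x,c/2)}$, so that the same
argument gives (\ref{shadow}).

\medskip
We will use that the series factors along a definite summand. Let
$L=L_0\oplus L_1$ be a $\Pi$-stable orthogonal decomposition with $Q$
positive definite on $L_0$. We may choose a period map whose values are
subspaces of $L_1\otimes\R$. The section $x_+$ then depends only on the
component of $x$ in $L_1$, and we obtain
\begin{equation}\label{product}
\Theta_0=\vartheta_{L_0}\cdot\Theta_{0,L_1},\qquad
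\vartheta_{L_0}=\sum_{x\in L_0}t^{Q(x)},
\end{equation}
where $\Theta_{0,L_1}$ is the series belonging to the action of $\Pi$ on
$L_1$.

We will also need a supply of examples. For $q=2$, $k=0$ the theta series
in the following lemma are those of Bruinier and Freitag \cite{bf}. Let
$q\ge1$ and let $L$ be the orthogonal sum of $q$ hyperbolic planes with
bases $e_i,f_i$ (isotropic vectors with $e_i\cdot f_i=1$) and a unimodular
lattice $K$ on which $Q$ is positive definite. Let $u_1,\dots,u_q\in K$ be
nonzero and pairwise orthogonal, with $Q(u_i)$ even. For $a\in\R$ we
consider the Eichler transformations
$$T_i^a(x)=x+a(x\cdot e_i)u_i-a(x\cdot u_i)e_i
-\tfrac12a^2(u_i\cdot u_i)(x\cdot e_i)e_i .$$
They act on mutually orthogonal subspaces of $V$. The $T_i=T_i^1$
therefore define a homomorphism $\Z^q\to O^+(L)$.

\begin{lemma}\label{torus}
Let $B=\R^q/\Z^q$ with this homomorphism, and let $v\in K\otimes\C$ be an
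isotropic vector orthogonal to all $u_i$. Then evaluation at $v$ is an
invariant linear form on $\cH_k$, and for a suitable orientation of $B$
one has
$$\langle\Theta_k(v),[B]\rangle
=\sum_{x\in K}(x,u_1)\cdots(x,u_q)(x,v)^k\,t^{Q(x)} .$$
The same formula holds for $\Theta_k^{\sh}$ with $K^{\sh}$ in place of
$K$. For $k=0$ the vector $v$ plays no role.
\end{lemma}

{\it Proof.}
The $T_i$ fix $v$. As period map we take the one sending
$(a_1,\dots,a_q)$ to the span of the vectors $T_i^{a_i}(e_i+f_i)$. These
vectors trivialize $H^+$ over $B$. Up to a constant factor the $i$-th
component of $x_+$ is
$$h_i(a_i)=x\cdot f_i+a_i(x\cdot u_i)
+(x\cdot e_i)\bigl(1+\tfrac12a_i^2Q(u_i)\bigr).$$
We compute $w_\Omega$ by counting with signs the solutions of
$h_1=\dots=h_q=\varepsilon$ for an irrational $\varepsilon$; all of them
are nondegenerate. If some $h_i$ is constant there is no solution.
Otherwise $x$ has trivial stabilizer in $\Z^q$, and its orbit contributes
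the product of the degrees of the maps $h_i:\R\to\R$. The degree of $h_i$
is $0$ if $x\cdot e_i\ne0$, and it is the sign of $x\cdot u_i$ if
$x\cdot e_i=0$.

So only the vectors $x=x_0+\sum b_ie_i$ with $b_i\in\Z$ and $x_0$ in $K$
(or $K^{\sh}$) contribute. For these one has $Q(x)=Q(x_0)$ and
$(x,v)=(x_0,v)$. The number $x_0\cdot u_i$ is an integer because $Q(u_i)$
is even, and $T_i$ subtracts it from $b_i$. Given $x_0$ there are
therefore $\prod_i|x_0\cdot u_i|$ contributing orbits, and the formula
follows.

\section{Computation of the theta series of a smooth family}
From now on $X$ is a closed connected oriented smooth $4$-manifold with
$b_1(X)=0$, and $L$ is $H^2(X;\Z)$ modulo torsion with the intersection
form. Thus $q=b^+(X)$ and $s=-\sigma(X)$. By a smooth family we mean a
smooth bundle $\pi:E\to B$ with fibre $X$ over a closed connected
manifold, with oriented fibres and with monodromy in $O^+(L)$. The last
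condition can always be met by passing to a double cover of $B$. We choose
a smooth family of metrics on the fibres; the spaces of self-dual harmonic
forms then define a period map.

We first show that the walls of short characteristic vectors are
homologically trivial. The standard facts on the Seiberg-Witten equations
that we use (the a priori bound, compactness, transversality, orientation
and the local model at a reducible solution) can be found in
\cite{morgan}, and for families in \cite{li-liu,bk}.

\begin{lemma}\label{vanishing}
Let $E\to B$ be a smooth family, let $m<s$, and let $\Omega$ be the set of
characteristic vectors $c\in L$ with $Q(c)=m$. Then $w_\Omega=0$. In
particular $N_k^{\sh}(m/4)=0$ for all $k$.
\end{lemma}

{\it Proof.}
We may assume that $\Omega$ is not empty, so that $d=(s-m)/8$ is a
positive integer. Let $S\to B$ be the covering whose points are the
isomorphism classes of spin$^c$ structures on the fibres whose first Chern
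class $c$ satisfies $Q(c)=m$. The Dirac operators of these structures have
complex index $d$. The map $S\to B_\Omega$ is a finite surjective
covering, so it is enough to show that the pull back $w$ of $w_\Omega$ to
$S$ vanishes.

At each point of $S$ we consider the equations
\begin{equation}\label{sw}
D_A\Phi=0,\qquad F_A^++i\mu=(\Phi\otimes\Phi^*)_0,
\end{equation}
where $\mu$ is a self-dual $2$-form with $\sup|\mu|\le1$. The
Weitzenb\"ock formula bounds $\sup|\Phi|$, and hence $\sup|F_A^+|$, in
terms of the metric alone. As $B$ is compact, there is an $R$ such that
(\ref{sw}) has no solution, reducible or not, at points of $S$ with
$|c_+|\ge R$. We take $R$ to be a regular value of $|c_+|$. Then
$S_R=\{|c_+|\le R\}$ is a compact manifold with boundary, and $w$ is the
image of the relative Euler class $w_R\in H^q(S_R,\partial S_R;\Q)$ of the
section $c_+$.

By Thom's theorem, $H_q(S_R,\partial S_R;\Q)$ is spanned by the classes of
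smooth maps $(Y,\partial Y)\to(S_R,\partial S_R)$ with $Y$ a compact
oriented manifold of dimension $q$. We pull the family back to such a $Y$
and have to show that $\langle w_R,[Y]\rangle=0$.

We choose a smooth family of forms $\mu$ over $Y$ with $\sup|\mu|<1$. Let
$\cM$ be the space of gauge equivalence classes of solutions of (\ref{sw})
over all points of $Y$. Its definition does not require a spin$^c$
structure on the whole family, since local choices are isomorphic by
isomorphisms that are unique up to gauge transformations. The space $\cM$
is compact and has no points over $\partial Y$.

A reducible solution exists precisely over the zeros of the section
$2\pi c_+-\mu_{\rm harm}$ of $H^+$, where $\mu_{\rm harm}$ is the harmonic
part of $\mu$. It is unique because $b_1(X)=0$. For generic $\mu$ the
following conditions hold.
\begin{itemize}
\item[a)] The zeros $y_1,\dots,y_r$ of this section are nondegenerate.
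\item[b)] The Dirac operator of the reducible solution over each $y_j$ is
surjective.
\item[c)] The irreducible part $\cM^*$ of $\cM$ is cut out transversally.
\end{itemize}
For b) one uses that $d>0$ and that adding a form $d^+a$ to $\mu$ moves
the reducible connection arbitrarily without changing $\mu_{\rm harm}$.
Let $\epsilon_j=\pm1$ be the sign of the zero $y_j$. No zero crosses
$\partial Y$ when $\mu$ is scaled down to $0$, hence
\begin{equation}\label{count}
\langle w_R,[Y]\rangle=\epsilon_1+\dots+\epsilon_r .
\end{equation}

The manifold $\cM^*$ has dimension $(2d-1-q)+q=2d-1$. It is oriented by
the orientations of $Y$ and $H^+$ and the complex orientation of the index
of $D_A$. At the reducible solution over $y_j$ the tangent space of $Y$
maps isomorphically onto the cokernel $H^+$ of the linearized equations. A
neighbourhood of this solution in $\cM$ is therefore modelled on
$(\ker D_A)/S^1=\C^d/S^1$. Its link is $\CP^{d-1}$. Up to a sign that does
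not depend on $j$, the link carries $\epsilon_j$ times the complex
orientation, since $\epsilon_j$ is the sign of the isomorphism
$T_{y_j}Y\to H^+$. Removing these neighbourhoods we obtain a compact
oriented manifold $\cM'\subset\cM^*$ whose boundary is the union of the
links.

It remains to extend the hyperplane classes of the links over $\cM'$. An
irreducible solution has no automorphisms. The local universal spin$^c$
structures therefore glue to a spin$^c$ structure on the vertical tangent
bundle $T$ of the family pulled back to $\cM'$. Let $\mathbf L$ be its
determinant line bundle. Since $\chi(X)=2+b_2(X)\ne0$ we can put
$$h=\frac1{2\chi(X)}\,\pi_!\bigl(c_1(\mathbf L)\cup e(T)\bigr)
\in H^2(\cM';\Q).$$
Over a link the family is $\CP^{d-1}\times X$. Constant gauge
transformations act with weight $2$ on the determinant line, so that
$c_1(\mathbf L)$ is there the sum of $c$ and $\pm2$ times the hyperplane
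class, with the same sign for all links. Thus $h$ restricts to this sign
times the hyperplane class. The integral of $h^{d-1}$ over $\partial\cM'$
is zero, which means that the sum (\ref{count}) is zero.

\medskip
Let $\Gamma_\vartheta$ be the group generated by $\tau\mapsto\tau+2$ and
$\tau\mapsto-1/\tau$. It has index $3$ in the modular group and has the
two cusps $\infty$ and $1$. We denote by $M_l$ the space of holomorphic
modular forms of weight $l$ and trivial character for $\Gamma_\vartheta$;
it is zero for odd $l$. A nonzero form in $M_l$ has $l/4$ zeros, counted
in the usual way. With
$$\vartheta_2=\sum_{n\in\Z}t^{(n+1/2)^2},\qquad
\vartheta_4=\sum_{n\in\Z}(-1)^nt^{n^2}$$
we have the forms
\begin{align*}
g_2&=\vartheta_4^4-\vartheta_2^4=1-24t+24t^2-\cdots\in M_2,\\
g_4&=\vartheta_2^4\vartheta_4^4/16=t-8t^2+\cdots\in M_4 .
\end{align*}
For even $l$ the products $g_2^{l/2-2j}g_4^j$ with $0\le j\le l/4$ are a
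basis of $M_l$. We recall that $\vartheta$ has no zeros in the upper half
plane and satisfies
\begin{equation}\label{jacobi}
\vartheta(-1/\tau)=(\tau/i)^{1/2}\vartheta(\tau),\qquad
\vartheta(1-1/\tau)=(\tau/i)^{1/2}\vartheta_2(\tau).
\end{equation}

\begin{theorem}\label{main}
Let $E\to B$ be a smooth family with fibre $X$, let $q=b^+(X)$,
$s=-\sigma(X)$ and $k\ge0$. Then
\begin{equation}\label{result}
\Theta_k=\vartheta^{s}\,G\qquad\text{with}\qquad
G\in H^q(B;\cH_k)\otimes M_{q+k}.
\end{equation}
In particular each $N_k(m)$ is a linear combination of the $N_k(j)$ with
$0\le j\le(q+k)/4$, with rational coefficients that depend only on $m$,
$s$ and $q+k$.
\end{theorem}

{\it Proof.}
The function $G=\Theta_k/\vartheta^s$ is holomorphic on the upper half
plane and at $\infty$. By (\ref{S}) and (\ref{jacobi}) it transforms with
weight $q+k$ under $\Gamma_\vartheta$. By (\ref{shadow}) its expansion at
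the other cusp is
\begin{equation}\label{othercusp}
\tau^{-q-k}G(1-1/\tau)=\Theta_k^{\sh}(\tau)/\vartheta_2(\tau)^s .
\end{equation}
The denominator begins with $2^st^{s/4}$. By Lemma \ref{vanishing} the
numerator has no terms of exponent smaller than $s/4$. So $G$ is
holomorphic at this cusp as well. The last assertion follows from the
triangular shape of the basis of $M_{q+k}$ given above.

\begin{remark}
\begin{itemize}
\item[a)] Let $q=0$, $k=0$ and let $B$ be a point. Then (\ref{result})
says that the theta series of $L$ is $\vartheta^s$. So $L$ has $2s$
vectors of square $-1$, which is Donaldson's theorem. If on the other hand
$q$ is arbitrary and $c$ is a characteristic vector fixed by the
monodromy, then $w_{\{c\}}=e$, and Lemma \ref{vanishing} contains the
rational case of the inequality of \cite{baraglia-constraints}.
\item[b)] For an arbitrary homomorphism $\Pi\to O^+(L)$ and $s>0$, formula
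(\ref{othercusp}) allows $G$ a pole of order up to $s/8$ at the cusp $1$.
We will see in Section 3 that such poles do occur.
\item[c)] The form $G$ can be nonzero for a smooth family. Let
$X=\CP^2\#4\overline{\CP}{}^2$, so that $L$ is the sum of a hyperbolic
plane and $K=\Z^3$. Every automorphism of $L$ is induced by a
diffeomorphism \cite{wall-diffeo}, so the homomorphism of Lemma
\ref{torus} is the monodromy of a mapping torus. Take $u_1=(2,2,2)$ and
$v=(1,\zeta,\zeta^2)$ with $\zeta=e^{2\pi i/3}$. One finds
$$\langle\Theta_3(v),[B]\rangle=12t-24t^2+\cdots=12\,\vartheta^3g_4 .$$
\end{itemize}
\end{remark}

In small weights the theorem takes an explicit form.

\begin{corollary}\label{small}
For a smooth family with fibre $X$ one has:
\begin{itemize}
\item[a)] If $q=2$, then $\Theta_0=e\cdot\vartheta^sg_2$. In particular
$$N_0(1)=(2s-24)\,e,\qquad N_0(2)=(2s^2-50s+24)\,e .$$
\item[b)] If $q=1$, then $\Theta_1=0$. If $q=3$, then
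$\Theta_1=N_1(1)\cdot\vartheta^sg_4$.
\item[c)] If $L$ is even and $q+k<s$, then $\Theta_k=0$.
\end{itemize}
\end{corollary}

{\it Proof.}
For a) and b) one compares the first coefficients, using $N_0(0)=e$ and
$N_1(0)=0$. In c) we have $L^{\sh}=L$ and $8\mid s$. So $\Theta_k$ is a
modular form of weight $s/2+q+k$ for the full modular group. By Lemma
\ref{vanishing} it vanishes to order at least $s/8$ in $e^{2\pi i\tau}$,
and this is more than one twelfth of the weight.

\medskip
We can also carry over the conclusion of Donaldson's theorem in its
original form.

\begin{corollary}\label{diagonal}
Let $E\to B$ be a smooth family with $\Theta_0\ne0$; this holds for
instance if $e\ne0$ in $H^q(B;\Q)$. Let $L_0$ be a negative definite
orthogonal summand of $L$ of rank $r$ that is stable under the monodromy.
Then every characteristic vector $c$ of $L_0$ satisfies
$$Q(c)\ge r-8\lfloor q/4\rfloor .$$
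If $q=2$, the lattice $L_0$ is diagonal.
\end{corollary}

{\it Proof.}
We write the minimum of $Q(c)$ as $r-8\delta$ with $\delta\in\Z$. By
Proposition \ref{modular}, applied to $L_0$ and a point,
$f=\vartheta_{L_0}/\vartheta^r$ is a modular function for
$\Gamma_\vartheta$. It is holomorphic on the upper half plane, has the
value $1$ at $\infty$, and has order $-\delta$ at the cusp $1$. It has
therefore $\delta$ zeros in the upper half plane modulo
$\Gamma_\vartheta$. By (\ref{product}) we have
$$G=f\cdot\Theta_{0,L_1}/\vartheta^{s-r},$$
so that every component of $G$ vanishes at these zeros. Some component is
a nonzero element of $M_q$, and hence $\delta\le q/4$. For $q=2$ we get
$\delta=0$ and $f=1$, so that $L_0$ has $2r$ vectors with $Q(x)=1$.

\section{Restriction to the mapping class group for $b^+=2$}
In this section $X$ is homeomorphic to $2\CP^2\#n\overline{\CP}{}^2$ with
$n\ge5$. Thus $L$ is odd, $q=2$ and $s=n-2$, and $D$ is a hermitian
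symmetric domain of complex dimension $n$. We put
$$\Gamma=O^+(L),\qquad J=\lceil s/8\rceil-1 .$$
Let $\Diff^+(X)$ and $\Homeo^+(X)$ be the groups of orientation preserving
diffeomorphisms and homeomorphisms that act on $L$ by elements of
$\Gamma$, and let $M^+(X)=\pi_0\Diff^+(X)$.

The classes of Section 1 with $k=0$ are pulled back from
$H^2(\Gamma;\Q)=H^2(\Gamma\backslash D;\Q)$ if $\Omega$ is
$\Gamma$-stable, and we use the same letters for these universal classes.
For $Q>0$ on $\Omega$, the class $N_0(\Omega)$ is, up to a sign depending
only on the orientation of $H^+$, the class of the sum over $x\in\Omega$
of the divisors $D_x=\{z\mid z\perp x\}$. For $1\le j\le J$ we let
$$W_j=N_0^{\sh}\bigl((s-8j)/4\bigr)\in H^2(\Gamma;\Q)$$
be the class belonging to the characteristic vectors with $Q(c)=s-8j$.

\begin{lemma}\label{independent}
For $1\le j\le J$ there is a homomorphism $\rho_j:\Z^2\to\Gamma$ with
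$$\rho_j^*W_j\ne0,\qquad\rho_j^*W_i=0\ \text{ for }i>j,\qquad
\rho_j^*e=0 .$$
The classes $e,W_1,\dots,W_J$ are linearly independent.
\end{lemma}

{\it Proof.}
Let $K=E_8^j\oplus\Z^{s-8j}$, with $Q$ the usual positive form. Since
$s-8j>0$, the sum of $K$ and two hyperbolic planes is odd and indefinite,
and hence isomorphic to $L$. Let $\alpha$ be a root of $E_8^j$ and $\beta$
a unit vector of $\Z^{s-8j}$. The vectors
$$u_1=2\alpha+2\beta,\qquad u_2=2\alpha-4\beta$$
are orthogonal, and we let $\rho_j$ be the homomorphism of Lemma
\ref{torus}. The shortest vectors of $K^{\sh}$ are the $2^{s-8j}$ vectors
$(0;\pm\frac12,\dots,\pm\frac12)$, and each of them has
$(x,u_1)(x,u_2)=-2$. Therefore
$$\langle\Theta_0^{\sh},[B]\rangle=-2^{s-8j+1}t^{(s-8j)/4}
+\text{higher terms},$$
which gives the first two assertions. The bundle $H^+$ is trivial over
this torus, so $\rho_j^*e=0$.

For the linear independence it is now enough to know that $e\ne0$. Up to
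sign, $e$ is the first Chern class of the ample line bundle of Baily and
Borel. The boundary of their compactification has dimension at most $1$,
so a neat finite cover of $\Gamma\backslash D$ contains complete curves.
On these $e$ has nonzero degree.

\medskip
For the next lemma we use the theorem of Bergeron, Li, Millson and Moeglin
\cite{blmm}, which rests on Arthur's classification. It implies that for a
neat congruence subgroup $\Gamma'\subset\Gamma$ the space
$H^2(\Gamma'\backslash D;\Q)$ is spanned by the classes of the images of
the $D_x$ with $x\in L$, $Q(x)>0$. The count of dimensions is of the kind
carried out by Bruinier \cite{bruinier}.

\begin{lemma}\label{basis}
The classes $e,W_1,\dots,W_J$ form a basis of $H^2(\Gamma;\Q)$.
\end{lemma}

{\it Proof.}
By the theorem just quoted and a transfer argument, $H^2(\Gamma;\Q)$ is
spanned by the $N_0(\Gamma x)$ with $x$ primitive and $Q(x)>0$. By Wall
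\cite{wall-orth}, the $O(L)$-orbit of a primitive vector is determined by
its norm and by whether or not it is characteristic. Write $L$ as the sum
of two hyperbolic planes and $\Z^s$. Each orbit then contains one of the
vectors
$$e_1+af_1,\qquad e_1+af_1+(1,0,\dots,0),\qquad
2e_1+2af_1+(1,\dots,1)$$
with $a\in\Z$. These are fixed by the isometry that is $-1$ on the second
hyperbolic plane and $1$ on its complement, and this isometry is not in
$\Gamma$. So the orbits under $\Gamma$ and under $O(L)$ are the same. The
characteristic vectors are the odd multiples of the primitive
characteristic vectors. M\"obius inversion shows now that the $N_0(m)$ and
the $N_0^{\sh}(m)$ together span $H^2(\Gamma;\Q)$.

The space $H_2(\Gamma;\C)$ is spanned by classes of closed surfaces, to
which Proposition \ref{modular} applies. To $\gamma\in H_2(\Gamma;\C)$ we
attach the function $\langle\Theta_0,\gamma\rangle/\vartheta^s$. By
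(\ref{shadow}) and what we have just shown, this map is injective. Its
values have weight $2$ for $\Gamma_\vartheta$ and are holomorphic except
at the cusp $1$. As $L$ is odd, $\Theta_0^{\sh}$ has no constant term. By
(\ref{othercusp}) the order of the pole is therefore less than $s/8$, that
is, at most $J$. A nonzero form of this kind vanishes at $\infty$ to order
at most $J+\frac12$, so these forms lie in a space of dimension at most
$J+1$. The assertion now follows from Lemma \ref{independent}.

\begin{theorem}\label{mcg}
Let $X$ be a smooth manifold homeomorphic to
$2\CP^2\#n\overline{\CP}{}^2$, $n\ge5$. Then $H^2(\Gamma;\Q)$ has
dimension $\lceil(n-2)/8\rceil$. The map
$$H^2(\Gamma;\Q)\longrightarrow H^2(M^+(X);\Q)$$
vanishes on the hyperplane spanned by $W_1,\dots,W_J$, and its image is
spanned by the image of $e$.
\end{theorem}

{\it Proof.}
The space $H_2(M^+(X);\Q)$ is spanned by classes of closed surfaces. Every
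homomorphism from the fundamental group of a closed surface to $M^+(X)$ is
the monodromy of a smooth family, since the map $B\Diff^+(X)\to BM^+(X)$
is $2$-connected. By Lemma \ref{vanishing} the $W_j$ vanish on all these
classes. The rest is Lemma \ref{basis}.

\medskip
The following consequences use only Lemmas \ref{vanishing} and
\ref{independent} and do not depend on \cite{blmm}.

\begin{corollary}
Let $X=2\CP^2\#n\overline{\CP}{}^2$ with $n\ge11$, so that $J\ge1$.
\begin{itemize}
\item[a)] The surjection $M^+(X)\to\Gamma$ has no section over any
subgroup of finite index of $\Gamma$.
\item[b)] Its kernel cannot be generated as a normal subgroup of $M^+(X)$
by fewer than $J$ elements.
\item[c)] The cokernel of
$$H_2(B\Diff^+(X);\Q)\longrightarrow H_2(B\Homeo^+(X);\Q)$$
contains $J$ linearly independent classes of topological bundles over the
torus. None of these bundles becomes smoothable over a finite cover of the
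torus, for any smooth structure on the fibre.
\end{itemize}
\end{corollary}

{\it Proof.}
The map $M^+(X)\to\Gamma$ is surjective by \cite{wall-diffeo}. The class
$W_1$ is nonzero, and by transfer it stays nonzero on every subgroup of
finite index. It vanishes on $M^+(X)$, which proves a).

Let $T(X)$ be the kernel. In the exact sequence
$$\mathrm{Hom}(T(X),\Q)^\Gamma\longrightarrow H^2(\Gamma;\Q)
\longrightarrow H^2(M^+(X);\Q)$$
the image of the first map contains $W_1,\dots,W_J$. An invariant
homomorphism is determined by its values on a set of normal generators,
and b) follows.

By the theorems of Freedman and Quinn \cite{freedman,quinn}, with the
correction in \cite{gghkp}, one has $\pi_0\Homeo^+(X)=\Gamma$. Each
$\rho_j$ is therefore the monodromy of a topological bundle over the
torus. The $W_i$ pair with these bundles by an invertible triangular
matrix, and they vanish on every smooth family whose fibre is homeomorphic
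to $X$. Passing to a finite cover of the torus multiplies the pairings by
the degree. This proves c).

\end{document}
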